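\documentclass[10pt]{article}
\usepackage{mathptmx}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Lop}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\par\noindent\textbf{Proof\,:} }
\newcommand{\epf}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\begin{center}
\textbf{\large Scaled norms of vorticity and a pointwise Kolmogorov length\\ for the three-dimensional Navier-Stokes equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For weak solutions of the forced three-dimensional Navier-Stokes equations on a periodic box, Gibbon's scaled vorticity norms $D_m$ have time averages bounded by $c\,Re^3$. For suitable weak solutions we prove the same bound for a stronger quantity, the space-time mean of $(L/\lambda)^4$, where $\lambda(x,t)$ is a local radius of analyticity of the velocity. Consequently the bound on $D_m$ survives when the box is cut into as many as $Re^{9/4}$ cells and the values of $D_m$ in the cells are added together. It also follows that $\nabla^n u\in L^{4/(n+1)}$ in space-time at positive times, for every $n\ge1$. The case $\nabla^2u\in L^{4/3}$ is the endpoint left open by the estimates of Constantin, Lions, and Vasseur and Yang.
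\end{abstract}

\section{\large Introduction}\label{intro}

How small can the structures in a turbulent flow be, and how many of them can be present at once? These questions are considered here for the Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u=\nu\Delta u-\nabla p+f,\qquad\qquad \dv u=0,
\end{equation}
on $\V=[0,L]^3_{per}$. With $\omega=\curl u$ and $\varpi_0=\nu L^{-2}$, Gibbon \cite{G12,G13} studied the variables
\begin{equation}\label{Dm}
D_m=\left(\varpi_0^{-1}\Omega_m\right)^{\alpha_m},\qquad
\Omega_m=\Big(L^{-3}\int_\V|\omega|^{2m}dV\Big)^{1/2m},\qquad \alpha_m=\frac{2m}{4m-3}.
\end{equation}
The central unconditional result about them, Theorem 1 of \cite{G13}, bounds their time averages by the Reynolds number:
\begin{equation}\label{old}
\langle D_m\rangle_T\le c\,Re^3+O(T^{-1}),\qquad\qquad 1\le m\le\infty.
\end{equation}
This gives a range of lengths running from the Kolmogorov length $LRe^{-3/4}$ at $m=1$ down to $LRe^{-3}$ at $m=\infty$. It is also the upper bound against which the critical lower bound and the intermittency mechanism of \cite{G13} are measured. For large $m$, however, $D_m$ responds only to the most intense structure in the box, so (\ref{old}) does not distinguish one such structure from very many.

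Two lines of work bear on this. The first starts from Foias, Guillop\'e and Temam \cite{FGT} and extends (\ref{old}) to $\|\nabla^nu\|_{2m}$ for $m\ge1$ \cite{G19,WWWZ}. Estimates of the spatially uniform radius of analyticity \cite{FT,DT,BJMT} are of the same global kind, and they stop at lengths far below Kolmogorov's.

The second line concerns integrability in space-time. Constantin \cite{Con} obtained $\nabla^2u\in L^q$ for $q<4/3$, and Lions \cite{Lions} obtained the weak space $L^{4/3,\infty}$. Vasseur \cite{V10} and Choi and Vasseur \cite{CV} treated higher derivatives, reaching $L^{4/(n+1),\infty}_{loc}$. Vasseur and Yang \cite{VY} reached the Lorentz spaces $\nabla^2u\in L^{4/3,q}_{loc}$ for all $q>4/3$, and noted that their argument misses the endpoint. Yang \cite{Y23} constructed a local length that controls every derivative, with unspecified constants $C_n$, and whose inverse lies in $L^{4,\infty}$. As he observes, this recovers (\ref{old}) at $m=\infty$ only in a weak-type form. To our knowledge these are the best results available; see also the recent account in \cite{WWWZ}.

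This paper proves one estimate that strengthens both lines. Let $|\nabla^nu|$ be the Euclidean norm of the full tensor of $n$th derivatives, and define
\begin{equation}\label{lam}
\lambda(x,t)^{-1}=\sup_{n\ge1}\left(\frac{|\nabla^nu(x,t)|}{\nu\,n!}\right)^{1/(n+1)},\qquad\qquad
\D(t)=L^{-3}\int_\V\left(L/\lambda\right)^4dV.
\end{equation}
The Taylor series of $u(\cdot,t)$ about $x$, grouped by degree, converges within distance $\lambda(x,t)$. The main result (Theorems \ref{main} and \ref{cells}) is
\begin{equation}\label{new}
\langle\D\rangle_T\le c\,Re^3+O(T^{-1}).
\end{equation}
Thus, in the $L^4$ mean, the inverse radius of analyticity obeys Kolmogorov's bound $L\lambda^{-1}\le c\,Re^{3/4}$. It will be seen that $D_m\le c(\D+1)$, so (\ref{new}) implies (\ref{old}), and that the same bound holds for the \emph{sum} of the $D_m$ over all cells of Kolmogorov size. The endpoint estimates $\nabla^nu\in L^{4/(n+1)}$ follow directly from (\ref{lam}). Our setting differs from that of (\ref{old}) in two ways: the solutions are suitable in the sense of Caffarelli, Kohn and Nirenberg \cite{CKN}, and an arbitrarily short initial layer is omitted from the averages. No regularity is assumed.

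The plan of rescaling about trajectories is due to Vasseur \cite{V10}. Vasseur and Yang \cite{VY} pointed out that the endpoint would follow from a local regularity criterion using only a power of $|\nabla u|$ \emph{below two}. The obstacle is that such a hypothesis does not control the time integral of the nonlinear term. The pressure-free criteria of \cite{Kwon,LWZ} likewise need a time exponent of at least two. In \S\ref{local} a criterion with exponent $7/4$ is proved. In \S\ref{weak} it is applied along particle paths, and in \S\ref{body} the outcome is expressed in terms of $Re$ and the $D_m$.

From now on the units are such that $L=\nu=1$. Write $\Lop g=\partial_tg+\dv(ug)-\Delta g$. A distributional solution of (\ref{NS}) is \emph{suitable} if $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $u$ is weakly continuous in $L^2$, $p\in L^{3/2}_{x,t}$, and
\begin{equation}\label{LEI}
\Lop\big(\tfrac12|u|^2\big)+|\nabla u|^2\le-\dv(pu)+f\cdot u
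\end{equation}
in distributions. On $\V$ we also take $u$ and $f$ to be divergence-free with zero mean, and require Leray's energy inequality from $t=0$. Such solutions exist for all time from any finite-energy data \cite{CKN,RRS}.

\section{\large A local regularity criterion with a subquadratic hypothesis}\label{local}

Let $B_R$ be the ball of radius $R$ about the origin and let $Q_R=B_R\times(-R^2,0]$. In this section $f$ may depend on time, and $c$ denotes absolute constants.

\begin{theorem}\label{loc}
There are absolute constants $0<\eps<1$ and $A\ge1$ with the following property. Let $u$ be suitable in $Q_1$ and suppose that
\begin{equation}\label{hyp}
\|u\|_{L^{7/4}(Q_1)}+\|\nabla u\|_{L^{7/4}(Q_1)}\le\eps,\qquad\qquad
\|\nabla^nf\|_{L^\infty(Q_1)}\le\eps\,n!\quad(n\ge0).
\end{equation}
Then $u(\cdot,0)$ is smooth near the origin and, for all $n\ge0$,
\begin{equation}\label{concl}
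|\nabla^n\omega(0,0)|\le A^{n+2}n!,\qquad
|\nabla^{n+1}u(0,0)|\le A^{n+2}n!\left(1+\|\nabla u(\cdot,0)\|_{L^1(B_1)}\right).
\end{equation}
\end{theorem}

The proof occupies the next four subsections. The number $\eps$ will be decreased finitely many times, and no constant $c$ depends on it. Put
\begin{equation}\label{ab}
a=\|\omega\|_{L^{5/3}(Q_1)}+\|f\|_{L^\infty(Q_1)},\qquad\qquad b=\|u\|_{L^{7/4}_tL^4_x(Q_1)}.
\end{equation}
By Sobolev's inequality, (\ref{hyp}) gives $a+b\le c\eps$.

\subsection{An energy estimate modulo gradients}

We use Wolf's local pressure projection \cite{Wolf,CW}. Let $\frac12\le R\le1$ and $1<s<\infty$. For $F\in W^{-1,s}(B_R)$, let $\Pi_RF$ be the zero-mean pressure in the Stokes problem
\[
-\Delta w+\nabla\Pi_RF=F,\qquad \dv w=0,\qquad w|_{\partial B_R}=0.
\]
Cattabriga's estimates \cite[Ch.~IV]{Galdi} state that $\Pi_R:W^{k,s}\to W^{k+1,s}$ is bounded for $k=-1,0,1$. By scaling, the bounds are uniform in $R$. Moreover, $\Pi_R\nabla\Phi$ is $\Phi$ minus its mean, and $\Pi_RF$ is harmonic if $\dv F=0$. Split the velocity as
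\[
u=v_R+h_R,\qquad\qquad h_R=\nabla\Pi_Ru.
\]
Then $h_R$ is a harmonic gradient, $\dv v_R=0$ and $\curl v_R=\omega$. Since $I-\nabla\Pi_R$ annihilates gradients,
\begin{equation}\label{compare}
\|v_\rho\|_{H^k(B_\rho)}\le c\|v_R\|_{H^k(B_\rho)}\quad(\tfrac12\le\rho\le R,\ k=0,1),\qquad
\|v_R\|_{L^{8/3}(B_R)}\le c\|\omega\|_{L^{5/3}(B_R)}.
\end{equation}
For the second bound, choose $\Phi$ so that $u-\nabla\Phi$ is divergence-free and tangent to $\partial B_R$. Then use the div-curl inequality $\|u-\nabla\Phi\|_{W^{1,5/3}}\le c\|\omega\|_{5/3}$ on a ball \cite{vW} and Sobolev's inequality. Define
\[
E(R)=\sup_{-R^2<t\le0}\|v_R(t)\|^2_{L^2(B_R)}+\|\nabla v_R\|^2_{L^2(Q_R)}.
\]
This is a bounded function of $R\in[\frac12,1]$, because $u$ lies in the energy class.

\begin{lemma}\label{energy}
If $u$ is suitable in $Q_1$ and $b\le1$, then $E(\frac12)\le c\,a^2$.
\end{lemma}
\pf Fix $\frac12\le\rho<R\le1$ and drop the subscript on $v_R$ and $h_R$. The hypothesis gives no control of the time integral of $h\otimes h$. However, $\dv(h\otimes h)=\frac12\nabla|h|^2$ can be put into the pressure. With
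\[
S=u\otimes u-h\otimes h=v\otimes u+h\otimes v,
\]
equation (\ref{NS}) reads $\partial_tu+\nabla(p+\frac12|h|^2)=\dv(\nabla v-S)+f$. Applying $\nabla\Pi_R$ gives
\begin{equation}\label{ht}
\partial_th=\nabla\big(\pi-p-\tfrac12|h|^2\big),\qquad\qquad \pi=\Pi_R\big(\dv(\nabla v-S)+f\big).
\end{equation}
The function under the gradient lies in $L^{3/2}(Q_R)$. Since $h$ is harmonic, it follows that $h\in W^{1,3/2}_tC^k_x$ on smaller balls, for every $k$. Hence $h$ times a cut-off is an admissible test function in (\ref{NS}). From $\Lop u=f-\nabla p$ and $\Lop h=\nabla(\pi-p)+v\cdot\nabla h$ we find
\begin{align*}
\Lop(u\cdot h)+2\nabla u:\nabla h&=f\cdot h-\dv(ph)+\dv\big((\pi-p)u\big)+u\cdot(v\cdot\nabla h),\\
\Lop\big(\tfrac12|h|^2\big)+|\nabla h|^2&=\dv\big((\pi-p)h\big)+h\cdot(v\cdot\nabla h).
\end{align*}
Subtracting the first identity from (\ref{LEI}) and adding the second eliminates $p$:
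\begin{equation}\label{LEIv}
\Lop\big(\tfrac12|v|^2\big)+|\nabla v|^2\le-\dv(\pi v)-v\cdot(v\cdot\nabla h)+f\cdot v.
\end{equation}

Let $\delta=R-\rho$. With norms taken over $B_R$, we have $\|h\|_4\le c\|u\|_4$, and therefore
\[
\|\pi\|_{8/5}\le c\left(\|\nabla v\|_2+\|u\|_4\|v\|_{8/3}+a\right),\qquad
\|\nabla h\|_{L^\infty(B_{R-\delta/2})}\le c\,\delta^{-2}\|u\|_4.
\]
Test (\ref{LEIv}) with a standard cut-off that equals $1$ on $Q_\rho$ and vanishes outside $Q_{R-\delta/2}$. Put $J=\|v\|_{L^{14/3}_tL^{8/3}_x(Q_R)}$. H\"older's inequality and the first bound in (\ref{compare}) give
\begin{align*}
E(\rho)&\le c\,\delta^{-2}\int_{-R^2}^0\Big\{(1+\|u\|_4)\|v\|_{8/3}^2+(\|\nabla v\|_2+a)\|v\|_{8/3}\Big\}dt\\
&\le c\,\delta^{-2}J\left\{(1+b)J+E(R)^{1/2}+a\right\}.
\end{align*}
Weak continuity extends the bound on $\|v(t)\|_{L^2(B_\rho)}$ from almost every $t$ to every $t$, including $t=0$.

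The norm of $v$ in $L^{16/3}_tL^{8/3}_x$ is at most $cE(R)^{1/2}$. By (\ref{compare}), its norm in $L^{5/3}_tL^{8/3}_x$ is at most $ca$. Since $\frac53<\frac{14}3<\frac{16}3$, interpolation in time gives $J\le cE(R)^{(1-\sigma)/2}a^\sigma$ with $\sigma=\frac5{77}$. By Young's inequality,
\[
E(\rho)\le c\,\delta^{-2}\big(E(R)+a^2\big)^{1-\sigma/2}a^\sigma\le\tfrac12E(R)+c\,(R-\rho)^{-4/\sigma}a^2.
\]
A bounded non-negative function that obeys this inequality for all $\frac12\le\rho<R\le1$ satisfies $E(\frac12)\le ca^2$, by the iteration lemma of \cite[Ch.~V, Lemma 3.1]{Gia}. (That lemma is used in a similar way in \cite{GP,Kwon}.) \epf

\subsection{Decay in a moving frame}

Given a time $t_*$, a length $r$ and a path $\gamma\in W^{2,3/2}$, define
\begin{equation}\label{frame}
u^{\gamma,r}(y,s)=r\big[u(\gamma(t)+ry,t)-\dot\gamma(t)\big],\qquad\qquad t=t_*+r^2s.
\end{equation}
This is again a suitable solution, with force $r^3f$ and pressure $r^2(p+r\ddot\gamma\cdot y)$. Its energy inequality follows by expanding $|u-\dot\gamma|^2$, as was done for $|u-h|^2$ above, and changing variables.

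From here on $v=v_{1/2}$, $h=h_{1/2}$ and $H(t)=\|h(t)\|_{C^4(B_{3/8})}$. Since $h$ is harmonic, $\|H\|_{L^{7/4}(-1/4,0)}\le cb$.

\begin{lemma}\label{bounded}
If $u$ is suitable in $Q_1$ and $a+b$ is below an absolute constant, then $|v|\le c\,a$ almost everywhere in $Q_{3/8}$.
\end{lemma}
\pf \emph{Step 1: one change of scale.} Let $0<\theta\le\frac18$, $t_*=0$ and $\gamma(t)=-\int_t^0h(0,t')\,dt'$. By (\ref{ht}), $\gamma\in W^{2,3/2}$. Also $|\gamma|\le cb\le\theta$ once $b$ is small in terms of $\theta$. Let $a'$ and $b'$ be the quantities (\ref{ab}) for $u^{\gamma,\theta}$.

The vorticity obeys $(\partial_t-\Delta)\omega=\curl(f-\dv S)$, and Lemma \ref{energy} gives
\[
\|S\|_{L^{5/3}(Q_{3/8})}\le\|v\|^2_{L^{10/3}(Q_{1/2})}+c\|H\|_{5/3}\sup_t\|v(t)\|_2\le c\,a(a+b).
\]
Let $\omega_1$ be the heat potential on $\mathbb R^3$ of $-\curl\dv(1_{Q_{3/8}}S)$. The parabolic Calder\'on-Zygmund inequality gives $\|\omega_1\|_{5/3}\le ca(a+b)$. In $Q_{3/8}$ the difference $\omega-\omega_1$ is a caloric function plus the heat potential of $\curl(1_{Q_{3/8}}f)$, and the latter is bounded by $c\|f\|_\infty$. Interior estimates therefore give $|\omega-\omega_1|\le ca$ on $Q_{1/4}$.

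For the velocity, use $\|v\|_{L^{7/4}_tL^4_x}\le ca$ and $|h(\gamma+\theta y,t)-\dot\gamma|\le c\theta H(t)$ for $|y|\le1$. After rescaling,
\[
a'\le c\,\theta^2a+c\,\theta^{-1}a(a+b),\qquad\qquad b'\le c\,\theta^{6/7}b+c\,\theta^{-25/28}a.
\]
Fix $\theta$ small. Then, whenever $a+b$ is below an absolute constant,
\begin{equation}\label{decay}
a'\le\theta^{3/2}a,\qquad\qquad b'\le\tfrac12b+c\,a.
\end{equation}

\emph{Step 2: iteration.} Let $(x_*,t_*)\in Q_{3/8}$ and start from $\frac12u(x_*+\frac12y,t_*+\frac14s)$, for which $a_0\le ca$ and $b_0\le cb$. If $a+b$ is small, then (\ref{decay}) can be applied indefinitely, because by induction $a_k\le\theta^{3k/2}a_0$ and $b_k\le b_0+ca_0$. Every path ends at the origin. At its final time the $k$th iterate is therefore a dilation of $u(\cdot,t_*)$ about $x_*$, minus a constant vector. Applying Lemma \ref{energy} to it and undoing the dilation gives
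\begin{equation}\label{camp}
\inf_\Phi\|u(\cdot,t_*)-\nabla\Phi\|_{L^2(B_r(x_*))}\le c\,a\,r^2.
\end{equation}
This holds for $r=\theta^k/4$, and hence for all $r\le\frac14$.

\emph{Step 3: summation.} Let $\eta$ be a radial mollifier supported in $B_1$, and write $\eta_r=r^{-3}\eta(\cdot/r)$. Since $\eta_{1/2}-\eta$ is radial with zero integral, it equals $\Delta\zeta$ for some $\zeta\in C_c^\infty(B_1)$. For any $\Phi$ we have $\Delta v=-\curl\curl(u-\nabla\Phi)$. Moving both derivatives onto $\zeta_r=r^{-3}\zeta(\cdot/r)$ and using (\ref{camp}), we find for $r\le\frac18$ that
\[
\big|(\eta_{r/2}-\eta_r)*v\big|(x_*,t_*)=r^2\big|\zeta_r*\Delta v\big|(x_*,t_*)\le c\,a\,r^{1/2}.
\]
Lemma \ref{energy} gives $|\eta_{1/8}*v|(x_*,t_*)\le ca$. Summing over dyadic $r$ proves the lemma. \epf

\subsection{Three derivatives of the vorticity}

Assume (\ref{hyp}) from now on. Since $u\in L^\infty_tL^2_x$, the field $h$ is bounded on $Q_{3/8}$, and by Lemma \ref{bounded} so is $u$. Serrin's interior theorem states that a bounded energy-class solution with a spatially smooth force has bounded spatial derivatives of all orders on smaller cylinders with the same top; see \cite{Serrin} and \cite[Ch.~13]{LR}. Thus all $\nabla^nu$ and $\partial_t\nabla^n\omega$ are bounded on $Q_{1/3}$, and $\nabla^nu$ is continuous up to $t=0$. These bounds are not controlled by $\eps$. They serve only to justify the calculations that follow.

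\begin{lemma}\label{three}
For $-\frac1{16}<t\le0$ we have $\|\omega(t)\|_{H^3(B_{1/4})}\le c\,\eps$.
\end{lemma}
\pf Let $d=\frac1{144}$ and $R_k=\frac13-3kd$, so that $R_4=\frac14$. By Lemma \ref{energy}, $\|\omega\|_{L^2(Q_{R_0})}\le c\eps$. It is enough to show, for $k=0,1,2,3$, that a bound $c\eps$ for $\omega$ in $L^2_tH^k_x(Q_{R_k})$ implies a bound $c\eps$ in $L^\infty_tH^k_x\cap L^2_tH^{k+1}_x$ on $Q_{R_{k+1}}$. The vorticity equation is
\[
(\partial_t+h\cdot\nabla-\Delta)\omega=\omega\cdot\nabla h+\curl\big(f-\dv(v\otimes v)\big).
\]
As in Tao \cite{Tao}, we use a cut-off that shrinks faster than the drift:
\[
\phi(x,t)=\chi_1\Big(|x|+\int_{-1/4}^tH\,dt'\Big)\chi_2(t).
\]
Here $\chi_1$ decreases smoothly from $1$ to $0$ on $[R_k-2d,R_k-d]$, and $\chi_2$ increases smoothly from $0$ to $1$ on $[-R_k^2,-R_{k+1}^2]$. Then $(\partial_t+h\cdot\nabla)\phi\le c$. For small $\eps$ we have $\int H\,dt\le d$, so $\phi=1$ on $Q_{R_{k+1}}$.

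Put $I=\sum_{j\le k}\|\phi\nabla^j\omega\|_2^2$. The energy estimate, with the last curl integrated by parts, is
\[
\dot I+\sum_{j\le k}\|\phi\nabla^{j+1}\omega\|_2^2\le cHI+c\left(\|\omega\|^2_{H^k(B_{R_k})}+\|v\otimes v\|^2_{H^{k+1}(B_{R_k-d})}+\eps^2\right).
\]
The Moser product inequality, Lemma \ref{bounded} and interior regularity for $\Delta v=-\curl\omega$ give
\[
\|v\otimes v\|_{H^{k+1}(B_{R_k-d})}\le c\|v\|_{L^\infty(B_{3/8})}\|v\|_{H^{k+1}(B_{R_k-d})}\le c\left(\|\omega\|_{H^k(B_{R_k})}+\eps\right).
\]
Gronwall's inequality completes the step. \epf

\subsection{All derivatives}\label{analytic}

Interior analyticity in space goes back to Kahane \cite{Kah}. What is needed here is a bound that uses only a time integral of the velocity. We adapt the decreasing radius of analyticity used for the Euler equations by Levermore and Oliver \cite{LO}.

\medskip\noindent\textbf{Proof of Theorem \ref{loc}\,:} Lemma \ref{three} and interior regularity for $\Delta u=-\curl\omega$ give, for $-\frac1{16}<t\le0$,
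\begin{equation}\label{ell}
\|u\|_{H^3(B_{1/8})}\le c\big(\eps+\|u\|_{L^1(B_1)}\big),\qquad
\|\nabla u\|_{H^2(B_{1/8})}\le c\big(\eps+\|\nabla u\|_{L^1(B_1)}\big).
\end{equation}
Rescale $Q_{1/8}$ to $Q_1$ and keep the same notation. All norms below are over $B_1$. With $U(t)=\|u(t)\|_{H^3}$ we now have
\[
\sup_t\|\omega\|_{H^3}\le c\eps,\qquad\int_{-1}^0U\,dt\le c\eps,\qquad|\nabla^nf|\le\eps\,n!.
\]

\emph{Step 1: weights.} For a bounded function $\kappa(t)\ge4\|u(t)\|_\infty$, to be chosen later, put
\[
\psi=\Big(1+t-|x|^2-\int_{-1}^t\kappa\,dt'\Big)_+,\qquad \psi_0=\psi_1=\psi_2=1,\qquad\psi_n=\psi^{n-2}\quad(n\ge3).
\]
Then $\psi_n\le\psi_{n-1}$ and $|\nabla\psi_n|\le2n\psi_{n-1}$. Where $\psi>0$ we have $(\partial_t+u\cdot\nabla)\psi\le1-\kappa/2$.

Let $\tau=\frac1{64}$ and $\beta_n=(n+1)^3\tau^n/n!$, so that $n\beta_n\le\frac18\beta_{n-1}$. Define
\begin{align*}
&y_n=\beta_n\|\psi_n\nabla^n\omega\|_2,\qquad z_n=\beta_n\|\psi_n\nabla^{n+1}u\|_2,\qquad d_n=\beta_n\|\psi_n\nabla^{n+1}\omega\|_2,\\
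&y_n^*=\frac{\tau^n}{n!}\|\psi_{n+2}\nabla^n\omega\|_\infty,\qquad z_n^*=\frac{\tau^n}{n!}\|\psi_{n+2}\nabla^{n+1}u\|_\infty.
\end{align*}
Fix $K\ge3$ and put $Y^2=\sum_{n=3}^Ky_n^2$ and $Z=\sum_{n=3}^Kny_n^2$. The constants below do not depend on $K$ or $\kappa$. Note that $y_0,y_1,y_2,d_2\le c\eps$ and $Y(-1)=0$.

\emph{Step 2: estimates at a fixed time.} For $w\in H^1_0$ we have $\|\nabla w\|_2^2=\|\curl w\|_2^2+\|\dv w\|_2^2$. Applied to $\psi_n$ times each $n$th derivative of $u$, with $n\ge3$, this gives
\[
\|\psi_n\nabla^{n+1}u\|_2\le\|\psi_n\nabla^n\omega\|_2+4n\|\psi_{n-1}\nabla^nu\|_2,\qquad\text{so that}\qquad z_n\le y_n+\tfrac12z_{n-1}.
\]
The embeddings $W^{1,6}\subset L^\infty$ and $H^1\subset L^6$, used in turn, give for $n\ge0$
\[
\|\psi_{n+2}\nabla^n\omega\|_\infty\le c\sum_{i=0}^2(n+1)^{2-i}\|\psi_{n+i}\nabla^{n+i}\omega\|_2.
\]
Hence $y_n^*\le c(n+1)^{-1}(y_n+y_{n+1}+y_{n+2})$, and likewise for $z_n^*$. By the Cauchy-Schwarz inequality,
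\begin{equation}\label{sums}
\sum_{n=0}^{K-2}y_n^*\le c(Y+\eps),\qquad
\sum_{n=0}^{K-2}z_n^*+\Big(\sum_{n=0}^Kz_n^2\Big)^{1/2}\le c\big(Y+\|\nabla u\|_{H^2}\big)\le c(Y+U).
\end{equation}

\emph{Step 3: evolution.} We have $\Lop\nabla^n\omega=\mathcal R_n+\nabla^n\curl f$, where by the Leibniz rule
\[
|\mathcal R_n|\le\sum_{j=0}^n\frac{n+1}{j+1}\binom nj|\nabla^{j+1}u|\,|\nabla^{n-j}\omega|.
\]
Let $n\ge3$. In each product, put in $L^\infty$ the factor that carries fewer derivatives of $\nabla u$ or $\omega$. Since $\psi_n=\psi_{j+2}\psi_{n-j}$ for $j\le n/2$, this gives
\[
\beta_n\|\psi_n\mathcal R_n\|_2\le16\sum_{j\le n/2}\left\{(n+1)z_j^*y_{n-j}+y_j^*z_{n-j}\right\}.
\]
In this range $(n+1)^2\le2(n+1)(n-j+1)$. Young's convolution inequality and (\ref{sums}) then yield
\begin{equation}\label{nonlin}
\sum_{n=3}^Ky_n\beta_n\|\psi_n\mathcal R_n\|_2\le c(Y+U)(Z+\eps^2).
\end{equation}
Multiply the equation for $\nabla^n\omega$ by $\beta_n^2\psi_n^2\nabla^n\omega$ and integrate. The transport term is handled by
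\[
\psi_n(\partial_t+u\cdot\nabla)\psi_n\le n\psi_{n-1}^2-\tfrac16n\kappa\psi_n^2.
\]
The cross term from the Laplacian is at most $\frac12d_n^2+8n^2\beta_n^2\|\psi_{n-1}\nabla^n\omega\|_2^2$. Therefore
\[
\frac12\frac{d}{dt}y_n^2+\frac12d_n^2+\frac{n\kappa}6y_n^2\le\frac9{64}d_{n-1}^2+y_n\beta_n\|\psi_n\mathcal R_n\|_2+c\,\eps(n+1)^4\tau^ny_n.
\]
On summing over $3\le n\le K$, every $d_{n-1}^2$ except $d_2^2$ is absorbed on the left. With (\ref{nonlin}),
\begin{equation}\label{ode}
\frac12\frac d{dt}Y^2+\frac\kappa6Z\le c_1(Y+U)(Z+\eps^2)+c_1\eps(Y+\eps).
\end{equation}

\emph{Step 4: conclusion.} Choose $\kappa=\frac14+c_2U$, with $c_2\ge6c_1$ large enough that $\kappa\ge4\|u\|_\infty$. As long as $Y\le1/(24c_1)$, the term in $Z$ on the right of (\ref{ode}) is absorbed, and Gronwall's inequality gives $Y\le c\eps$. For small $\eps$, continuity shows that this bound holds on all of $[-1,0]$, for every $K$.

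Also $\int\kappa\,dt\le\frac12$, so $\psi(0,0)\ge\frac12$. Now (\ref{sums}) gives
\[
|\nabla^n\omega(0,0)|\le c\,\eps\,128^nn!,\qquad|\nabla^{n+1}u(0,0)|\le c\,128^nn!\big(\eps+\|\nabla u(\cdot,0)\|_{H^2}\big).
\]
Undoing the rescaling and using (\ref{ell}) proves (\ref{concl}). \epf

\section{\large Weak solutions and a field of length scales}\label{weak}

Let $u$ be suitable on $\V\times(0,T]$. Suppose that the force $f(x)$ satisfies, for some $0<\ell_f\le1$,
\begin{equation}\label{force}
\|\nabla^nf\|_\infty\le n!\,\ell_f^{-n-3}\qquad(n\ge0).
\end{equation}
Every real-analytic force does so, and for $f=0$ we take $\ell_f=1$. Two classical facts are needed.
\begin{enumerate}
\item For almost every $t$ the field $u(\cdot,t)$ is real-analytic. Indeed, $u$ is a strong solution on an open set of times of full measure \cite{RRS}, and strong solutions with an analytic force are analytic in space \cite{FT}. At these times $\lambda$ is defined and positive everywhere.
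\item Since $u\in L^2_tH^1_x$ is divergence-free, it has a DiPerna-Lions flow $X(\xi,t)$ \cite{DL}. Each map $X(\cdot,t)$ preserves Lebesgue measure on $\V$. For almost every $\xi$, the path $X(\xi,\cdot)$ is absolutely continuous and solves $\dot X=u(X,t)$.
\end{enumerate}
We also use the vorticity analogue of $\lambda^{-1}$, namely $\mu=\sup_{n\ge0}\left(|\nabla^n\omega|/n!\right)^{1/(n+2)}$. It satisfies $\mu\le2\lambda^{-1}$.

\begin{theorem}\label{main}
For $0<t_0<T$ put $\E=\int_0^TD_1\,dt+T\ell_f^{-4}+t_0^{-1}$. There is an absolute constant $c$ such that
\begin{equation}\label{mainest}
\int_{t_0}^T\D\,dt=\int_{t_0}^T\!\!\int_\V\lambda^{-4}\,dV\,dt\le c\,\E.
\end{equation}
Moreover, there is a function $W$ with $\int_\V W\,d\xi\le c\,\E$ such that, for almost every $\xi$,
\begin{equation}\label{lag}
\sup_{t_0\le t\le T}\mu\big(X(\xi,t),t\big)^2\le W(\xi).
\end{equation}
\end{theorem}
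\pf As in Crippa and De Lellis \cite{CDL}, we follow a maximal function of $\nabla u$ along the flow. A second maximal function, in time, takes the place of the covering by skewed cylinders used in \cite{VY,Y23}. Extend $u$ periodically and define
\begin{align*}
g(\xi,t)&=\sup_{0<r\le1}\Big(\frac1{|B_r|}\int_{B_r(X(\xi,t))}|\nabla u(x,t)|^{7/4}dV\Big)^{4/7},\\
G(\xi,t)&=g(\xi,t)+\sup_{0<s\le t}\Big(\frac1s\int_{t-s}^tg(\xi,t')^{7/4}dt'\Big)^{4/7}.
\end{align*}
Apply the Hardy-Littlewood theorem in $L^{8/7}$, first in $t$ and then in $x$, using the preservation of measure in between. This gives
\begin{equation}\label{HL}
\int_0^T\!\!\int_\V G^2\,d\xi\,dt\le c\int_0^T\!\!\int_\V g^2\,d\xi\,dt\le c\int_0^T\|\nabla u\|_2^2\,dt=c\int_0^TD_1\,dt.
\end{equation}
This is the step that requires an exponent below two in (\ref{hyp}).

For almost every $\xi$ the path $\gamma=X(\xi,\cdot)$, lifted to $\mathbb R^3$, has $\dot\gamma\in L^2(0,T)$. Along it, for almost every time,
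\[
u(\gamma+y,t)-\dot\gamma=\int_0^1y\cdot\nabla u(\gamma+sy,t)\,ds.
\]
By Minkowski's inequality, the $L^{7/4}$ mean of this expression over $|y|<r$ is at most $r\,g(\xi,t)$.

Fix $t_*\in[t_0,T]$ and $r\le\min\{\eps\ell_f,\sqrt{t_*}\}$, and let $\tilde u=u^{\gamma,r}$ as in (\ref{frame}). By (\ref{force}), the rescaled force obeys (\ref{hyp}). Furthermore,
\begin{align}
\|\tilde u\|_{L^{7/4}(Q_1)}+\|\nabla\tilde u\|_{L^{7/4}(Q_1)}&\le c_3r^2\Big(r^{-2}\int_{t_*-r^2}^{t_*}g^{7/4}dt\Big)^{4/7},\label{small}\\
\|\nabla\tilde u(\cdot,0)\|_{L^1(B_1)}&\le c_3r^2g(\xi,t_*),\label{final}
\end{align}
where (\ref{final}) holds for almost every $t_*$.

The path $\gamma$ need not lie in $W^{2,3/2}$. Take smooth paths $\gamma_k$ with $\gamma_k(t_*)=\gamma(t_*)$ and $\dot\gamma_k\to\dot\gamma$ in $L^2$. By continuity of translations and dominated convergence, $u^{\gamma_k,r}\to\tilde u$ in $L^{7/4}_tW^{1,7/4}_x(Q_1)$. At the final time these fields differ from $\tilde u$ only by constant vectors. Hence, if the right side of (\ref{small}) is at most $\eps/2$, Theorem \ref{loc} applies to $u^{\gamma_k,r}$ for large $k$, and (\ref{concl}) holds for $\tilde u$.

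To prove (\ref{mainest}), take the largest permitted $r$ with $c_3r^2G(\xi,t_*)\le\eps/2$. Then (\ref{concl}) and (\ref{final}) give $\lambda^{-1}\le2A/r$ at $(X(\xi,t_*),t_*)$. Thus, almost everywhere,
\[
\lambda\big(X(\xi,t),t\big)^{-4}\le c\left(G(\xi,t)^2+\ell_f^{-4}+t^{-2}\right).
\]
Integrate this, using (\ref{HL}) and the preservation of measure.

To prove (\ref{lag}), note that by H\"older's inequality the right side of (\ref{small}) is at most $c_3r\big(\int_0^Tg^2dt\big)^{1/2}$. So one value of $r$ serves for every $t_*\in[t_0,T]$. The first bound in (\ref{concl}) gives $\mu\le A/r$, which is (\ref{lag}) with
\[
W=c\Big(\int_0^Tg^2dt+\ell_f^{-2}+t_0^{-1}\Big).
\]
Its integral is at most $c\E$, by (\ref{HL}) and $\ell_f^{-2}\le T\ell_f^{-4}+T^{-1}$. \epf

\noindent\textbf{Remark:} Since $|\nabla u|\le\lambda^{-2}$, we have $D_1\le\D$. The linear dependence of (\ref{mainest}) on the dissipation is therefore optimal.

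\begin{corollary}\label{endpoint}
For every $n\ge1$,
\begin{equation}\label{end}
\int_{t_0}^T\!\!\int_\V|\nabla^nu|^{4/(n+1)}dV\,dt\le c\,n^4\E.
\end{equation}
In particular $\nabla^2u\in L^{4/3}(\V\times(t_0,T))$. In addition, for $n\ge0$, we have $\nabla^n\omega\in L^s(t_0,T;L^q(\V))$ whenever $\frac1s+\frac1q=\frac{n+2}2$ and $0<q\le s\le\infty$. For example, $\nabla\omega\in L^2(t_0,T;L^1(\V))$.
\end{corollary}
\pf We have $|\nabla^nu|\le n!\lambda^{-n-1}$ and $(n!)^{4/(n+1)}\le n^4$, so (\ref{mainest}) gives (\ref{end}). Theorem \ref{main} also gives $\mu\in L^4_tL^4_x\cap L^\infty_tL^2_x$. The second statement follows from H\"older's inequality and $|\nabla^n\omega|\le n!\mu^{n+2}$. \epf

The derivatives here are the classical ones at almost every time. For $n\le3$ they are integrable by (\ref{end}), and so agree with the distributional derivatives. The mixed norms in Corollary \ref{endpoint} were obtained in \cite{Y23} with a weak space in time.

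\section{\large Body-forced flow and the $D_m$ cell by cell}\label{body}

\subsection{The estimate in terms of $Re$}

Take narrow-band forcing, as in \cite{DF}: $f(x)$ is a trigonometric polynomial with wavenumbers at most $k_f$. In this section constants may depend on $k_f$. Fix $t_0>0$ and write
\[
Gr=\|f\|_2,\qquad Re^2=\frac1T\int_0^T\|u\|_2^2\,dt,\qquad\langle F\rangle_T=\frac1T\int_{t_0}^TF\,dt.
\]
Terms $O(T^{-1})$ refer to large $T$ and may depend on the initial energy, on $f$ and on $t_0$.

Divide $\V$ into $N^3$ equal cubes $\V_j$ and define
\[
D_m^{(j)}=\|\omega\|^{\alpha_m}_{L^{2m}(\V_j)},\qquad
D_{n,m}^{(j)}=\|\nabla^nu\|^{\alpha_{n,m}}_{L^{2m}(\V_j)},\qquad\alpha_{n,m}=\frac{2m}{2m(n+1)-3}.
\]
For $N=1$ these are the variables of \cite{G13} and \cite{G19} respectively. For general $N$,
\begin{equation}\label{ellp}
D_m=\Big(\sum_j\big[D_m^{(j)}\big]^{4m-3}\Big)^{1/(4m-3)},\qquad\qquad D_\infty=\max_jD_\infty^{(j)}.
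\end{equation}
So (\ref{old}) controls the $\ell^{4m-3}$ norm of the cell values. The next theorem controls their $\ell^1$ norm.

\begin{theorem}\label{cells}
Let $u$ be a suitable weak solution with $Re\ge1$. Then $\langle\D\rangle_T\le c\,Re^3+O(T^{-1})$. For every integer $1\le N\le Re^{3/4}$,
\begin{equation}\label{cellest}
\Big\langle\sum_{j=1}^{N^3}\ \sup_{1\le m\le\infty}D_m^{(j)}\Big\rangle_T\le c\,Re^3+O(T^{-1}).
\end{equation}
The same bound holds if the summand is the supremum of $n^{-4}D_{n,m}^{(j)}$ over all $n\ge1$ and $\frac2{n+1}\le m\le\infty$.
\end{theorem}
\pf The conversion to $Re$ follows Doering and Foias \cite{DF}. The energy inequality bounds $\|u(t)\|_2$ uniformly in time and gives $T^{-1}\int_0^TD_1\,dt\le Gr\,Re+O(T^{-1})$. Testing (\ref{NS}) with $f$ gives $Gr\le c(Re^2+Re)+O(T^{-1})$. Since $\|\nabla^nf\|_\infty\le c\,k_f^nGr$, condition (\ref{force}) holds with $\ell_f^{-1}=c(1+Gr^{1/3})$. Hence
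\[
\E/T\le c\big(Re^3+Re^{8/3}\big)+O(T^{-1}),
\]
and the first assertion follows from (\ref{mainest}).

Now fix a time at which $u$ is analytic and not identically zero. If $|y-x|<\lambda(x)$, Taylor expansion along the segment from $x$ to $y$ gives, for $n\ge1$,
\[
|\nabla^nu(y)|\le\sum_{k\ge0}\frac{(n+k)!}{k!}\frac{|y-x|^k}{\lambda(x)^{n+k+1}}=\frac{n!}{(\lambda(x)-|y-x|)^{n+1}}.
\]
Thus $\lambda(y)\ge\lambda(x)-|y-x|$, so $\lambda$ is Lipschitz in $x$ with constant $1$.

Let $r_j$ be the minimum of $\lambda$ on the closed cube $\V_j$, and let $I_j=\int_{\V_j}\lambda^{-4}dV$. If $r_j\le1/N$, then $\lambda\le2r_j$ on a subset of $\V_j$ of volume at least $r_j^3/8$, so $r_j^{-1}\le128I_j$. In all cases, therefore, $r_j^{-1}\le N+128I_j$.

Put $s=2m(n+1)\ge4$. Since $\alpha_{n,m}\le4/(n+1)$,
\[
D_{n,m}^{(j)}\le(n!)^{\alpha_{n,m}}\Big(\int_{\V_j}\lambda^{-s}dV\Big)^{1/(s-3)}\le n^4\left(r_j^{-(s-4)}I_j\right)^{1/(s-3)}\le n^4(N+128I_j).
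\]
The final bound also holds for $m=\infty$. Moreover $D_m^{(j)}\le2D_{1,m}^{(j)}$, because $|\omega|^2\le2|\nabla u|^2$. Each of the two sums in the theorem is therefore at most $2(N^4+128\D)$. Averaging in time and using $N^4\le Re^3$ completes the proof. \epf

\subsection{Consequences for intermittency}

For $N=1$, (\ref{cellest}) gives (\ref{old}). The last part of Theorem \ref{cells} then gives the estimates of \cite{G19} for $n\ge1$, with constants of order $n^4$ and with the range $m\ge1$ extended to $m\ge2/(n+1)$.

The size of the gain for large $N$ can be seen from Kolmogorov's picture, used here only as an illustration. Suppose that $|\omega|\sim Re^{3/2}$ throughout the box and that $N\sim Re^{3/4}$. Then $D_m\sim Re^{3\alpha_m/2}$, so (\ref{old}) is attained only at $m=1$, and at $m=\infty$ it has a factor $Re^{9/4}$ to spare. In contrast, $D_m^{(j)}\sim Re^{3/4}$ in every cell, so $\sum_jD_m^{(j)}\sim Re^3$ for every $m$.

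Theorem \ref{cells} also counts intense events. The conditional criterion of \cite{G13} involves a critical level of the form $Re^{3\delta}$. By (\ref{cellest}), the mean number of cells in which some $D_m^{(j)}$ exceeds this level is at most $c\,Re^{3(1-\delta)}+O(T^{-1})$. The smallest length in the hierarchy, $Re^{-3}$, corresponds to $\delta=1$. On average it can be reached in only a bounded number of the $Re^{9/4}$ cells.

\section{\large Conclusion}

For suitable weak solutions, the bounds on the $D_m$, their extension to higher derivatives, and the endpoint space-time estimates all follow from one fact. Up to lower-order terms, the integral of the inverse fourth power of the local radius of analyticity is controlled by the energy dissipation. The proof rests on treating the harmonic part of the velocity as a drift whose interaction with itself is a pressure, so that its square never needs to be integrated in time.

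These estimates have the scaling of the energy. They do not exclude singularities, and they leave the conditional criteria of \cite{G13} as they stand. They do suggest a numerical test. The global $D_m$ have been found to decrease with $m$ in simulations \cite{Don}, and (\ref{ellp}) shows that this would happen even if all cells behaved alike. The sums $\sum_jD_m^{(j)}$ over cells of Kolmogorov size are free of that effect. It would be useful to know how they vary with $m$, and how the total is shared between a few intense cells and many ordinary ones.

\end{document}
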